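\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fn{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\fgl{{\mathfrak{gl}}}
\def\bG{{\mathbf G}}
\def\bH{{\mathbf H}}
\def\bA{{\mathbf A}}
\def\bS{{\mathbf S}}
\def\bU{{\mathbf U}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\s{\sigma}
\def\l{\lambda}
\def\e{\varepsilon}
\def\vp{\varpi}
\def\vol{{\rm vol}}

\newcommand\proof{{\noindent {\em Proof}.}\hspace{2mm}}
\newcommand\qed{{\hfill\hfill $\Box$}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title{Fourier transforms of invariant distributions\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

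\begin{abstract}
We extend Harish-Chandra's theorem on the local integrability of Fourier
transforms of invariant distributions on a reductive Lie algebra to local
fields of good characteristic, for groups with smooth center, with one
exception in characteristic two. For split groups we prove that these
restrictions are necessary.
\end{abstract}

\section{Introduction}

Let $\bG$ be a connected reductive group over a non archimedean local field
$F$, with Lie algebra $\fg$. Consider an invariant distribution on $\fg$ or
on $\fg^*$, supported in the closure of the conjugates of a compact set.
Orbital integrals are the basic examples. When $F$ has characteristic zero,
a fundamental theorem of Harish-Chandra \cite[Theorem 4.4]{hc} asserts that
its Fourier transform is a locally integrable function.

What happens in characteristic $p>0$ is an old question. Cluckers, Gordon and
Halupczok \cite{cgh} transferred the result for orbital integrals from
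characteristic zero, when $p$ exceeds an unspecified bound depending on the
root datum. For $GL_n$, the related problem for characters was studied by
Rodier \cite{rod} and Lemaire \cite{lem}; see \cite{agks} for recent work on
the analysis of $\fgl_n$ in small characteristic. The classical proof bounds
the Fourier transform by $|D|^{-1/2}$, where $D$ is the discriminant, and then
uses that there are finitely many conjugacy classes of Cartan subalgebras.
This breaks down when $p$ divides the order of the Weyl group. Already for
$\fgl_2$ in characteristic two, $|D|^{-1/2}=|{\rm trace}|^{-1}$ is not locally
integrable.

In this paper we prove that {\it if $p$ is good for $\bG$ and the center of
$\bG$ is smooth, all these Fourier transforms are locally integrable}, and
even locally $L^{1+\e}$ (Theorem \ref{main}). For distributions on $\fg$, as
opposed to $\fg^*$, one must also exclude factors $PGL_2$ when $p=2$. This
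covers $GL_n$ and all its forms in every characteristic, the orthogonal and
symplectic groups for $p\ne 2$, and the exceptional groups for $p>3$ ($p>5$
for $E_8$). No tameness is assumed. Conversely, {\it for a split group the
theorem on $\fg$ is false as soon as one of these conditions fails}
(Theorem \ref{sharp}). To our knowledge both statements are new.

The first part of the paper is valid for any $\bG$ and any $p$. We show that,
when regular semisimple elements exist, local integrability is equivalent to
Howe's finiteness property. The main tool is an alternating sum of projectors
indexed by the facets of the building. Such sums come from the work of
Schneider and Stuhler \cite{ss}, Meyer and Solleveld \cite{ms}, and
Bezrukavnikov, Kazhdan and Varshavsky \cite{bkv}, and we borrow the
cancellation argument from \cite{bkv,bcm}. We apply it to lattices in the
Heisenberg group of $\fg\oplus\fg^*$, so that the projectors have finite rank.
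This expands the Fourier transform into a series of conjugates of finitely
many test functions, which can be estimated near the discriminant without
classifying Cartan subalgebras.

In the second part we decide when the finiteness property holds. It was
discovered by Howe \cite{howe} for $GL_n$, and we use his contraction
argument. For split groups in characteristic $p$ it was investigated by Witte
\cite{witte}, who also found that it fails at bad primes. We include proofs of
what we need.

\section{Integrability and finiteness}

\subsection{The two properties}

Let $\cO$ be the ring of integers of $F$, $\vp$ a uniformizer, $q=|\vp|^{-1}$,
and $\psi$ a character of $F$ trivial on $\cO$ but not on $\vp^{-1}\cO$. Let
$G=\bG(F)$. We denote by $V$ one of the spaces $\fg,\fg^*$ and by $W$ the
other one. The group $G$ preserves their Haar measures. Let $\cS(W)$ be the
space of test functions, that is, locally constant functions with compact
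support. For $f\in\cS(W)$ and a distribution $T$ on $V$, let
$$\hat f(v)=\int_Wf(w)\psi(\langle v,w\rangle)dw, \qquad \hat T(f)=T(\hat f).$$
If $\Omega\subset V$ is closed and invariant, $J(\Omega)$ is the space of
$G$-invariant distributions supported in $\Omega$. Let $J_c(V)$ be the union of
the spaces $J(\overline{G\omega})$, for $\omega\subset V$ compact.

We say that $V$ has the {\it finiteness property} if, for every compact
$\omega$ and every lattice $L\subset V$, the restrictions of the elements of
$J(\overline{G\omega})$ to the $L$-periodic test functions form a finite
dimensional space. Equivalently, the restrictions of their Fourier transforms
to any given lattice of $W$ form a finite dimensional space.

Over an algebraic closure $\bar F$, call $X\in W$ {\it regular semisimple} if
it is fixed by a maximal torus $\bA$, and $\fg\cdot X$ is the sum of the
weight spaces of $\bA$ in $W$ of non zero weight. Such elements exist in $\fg$
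if and only if $d\alpha\ne 0$ for each root $\alpha$. They exist in $\fg^*$ if
and only if each $h_\alpha=d\alpha^\vee(1)$ is non zero. These conditions fail
only when $p=2$ and $\bG_{\bar F}$ has a direct factor $Sp_{2n}$, respectively
$SO_{2n+1}$, with $n\ge 1$.

\begin{theo}\label{equiv}
Let $\bG$ be any connected reductive group over $F$.
\begin{enumerate}
\item If $\hat T$ is locally integrable for every $T\in J_c(V)$, then $V$ has
the finiteness property.
\item Suppose that $V$ has the finiteness property and that $W$ has regular
semisimple elements. Then there exists $\e>0$ such that
$\hat T\in L^{1+\e}_{loc}(W)$ for every $T\in J_c(V)$.
\end{enumerate}
\end{theo}

The first assertion is formal. Since $\cS(V)$ has countable dimension,
$J(\overline{G\omega})$ is a Fr\'echet space for pointwise convergence. If
$\Lambda\subset W$ is a lattice, the map $T\mapsto\hat T|_\Lambda\in
L^1(\Lambda)$ has a closed graph, hence is continuous. So there are test
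functions $f_1,\ldots,f_n$ such that
$\|\hat T\|_{L^1(\Lambda)}\le\max_i|T(f_i)|$, and our map has finite rank.

The rest of this section is devoted to the second assertion. The letter $c$
stands for positive constants that depend only on $\bG$ and $F$. Constants
denoted $C$ may also depend on the distribution and the lattices that have
been fixed. Both may change from line to line.

\subsection{Lattices and the building}

Let $\cB$ be the reduced Bruhat--Tits building of $G$. For $y\in\cB$, denote by
$V_y$ and $W_y$ the Moy--Prasad lattices of depth $0+$, namely $\fg_{y,0+}$ and
$$\fg^*_{y,0+}=\{\xi\in\fg^*,\ \xi(\fg_{y,0})\subset\vp\cO\};$$
see \cite{mp} and \cite[\S 3]{bkv}. They depend only on the facet $\s$
containing $y$, and we also write them $V_\s$, $W_\s$. We have
$\langle V_\s,W_\s\rangle\subset\cO$. For $M=V$ or $W$ we use the following
standard properties.

\begin{enumerate}
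\item[(L1)] $M_{g\s}=gM_\s$ for $g\in G$.
\item[(L2)] Let $\bS$ be a maximal split torus, and choose an origin in its
apartment. For $y$ in that apartment, $M_y=\bigoplus_aM^a(a(y))$, where $a$
runs over the weights of $\bS$ and $M^a(t)$ is a lattice in the weight space
$M^a$. For $a\ne 0$, the step function $t\mapsto M^a(t)$ is increasing and left
continuous, it jumps only when $\{a=t\}$ is a wall, and
$M^a(t+1)=\vp^{-1}M^a(t)$.
\end{enumerate}

Fix a vertex $o$, with parahoric subgroup $K$, and an apartment $\cA$ with
origin $o$ and torus $\bS$. Every facet is $K$-conjugate to a facet of $\cA$.
We give $V$ and $W$ the $K$-invariant norms with unit balls $V_o$ and $W_o$.
Let $\cB(R)$ be the set of facets at distance at most $R$ from $o$. It has at
most $Cq^{cR}$ elements.

For an integer $r\ge 0$, let
$$\Omega_r=\bigcup_{x\ {\rm vertex}}\vp^{-r}V_x.$$
There are finitely many $G$-orbits of vertices, so $\Omega_r$ is of the form
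$G\omega$ with $\omega$ compact. Conversely, any such set is contained in some
$\Omega_r$.

\begin{lemm}\label{domain}
For $m\ge 0$, the set $\{v\in\Omega_r,\ |v|\le q^m\}$ is stable under the
translations of norm at most $q^{-cm-C}$. In particular $\Omega_r$ is open and
closed.
\end{lemm}

\proof Let $v\in\vp^{-r}V_x$ with $|v|\le q^m$. It is enough to find a vertex
$x'\in\cB(cm+C)$ such that $v\in\vp^{-r}V_{x'}$. We may suppose that $x\in\cA$.
Write $x=x_0+\l$, where $x_0$ belongs to a fixed finite set of vertices and
$\l$ to the lattice of translations defined by the cocharacters of $\bS$.
Choose a closed Weyl chamber containing $\l$. Its lattice points form a monoid
with finitely many generators $\l_i$, and $\l=\sum n_i\l_i$. Let
$$\l'=\sum\min(n_i,m+C)\l_i, \qquad x'=x_0+\l'.$$
If the weight $a$ is non positive on the chamber, then $a(\l')\ge a(\l)$. If it
is non negative, then $a(\l')=a(\l)$ or $a(\l')\ge m+C$. In each case, for $C$
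a large enough integer, (L2) shows that the $a$-component of $v$ belongs to
$\vp^{-r}V_{x'}$. \qed

\subsection{An alternating sum of projectors}

Fix an integer $N\ge 0$ and let $\Gamma_\s=\vp^N(W_\s\oplus V_\s)$. This
compact group acts on $\cS(W)$: the first factor by translations, the second
one by multiplication by the characters $\psi(\langle v,\cdot\rangle)$. The two
actions commute because $\langle V_\s,W_\s\rangle\subset\cO$. Let $P_\s$ be the
average over $\Gamma_\s$. Explicitly, $P_\s$ averages a function over the
cosets of $\vp^NW_\s$ and restricts it to the annihilator of $\vp^NV_\s$. Thus
it has finite rank, and $P_{g\s}=gP_\s g^{-1}$.

\begin{prop}\label{proj}
There exist a $G$-equivariant endomorphism $u$ of $\cS(W)$, and sets of facets
$\Sigma_m\subset\cB(cm+c)$ for $m\ge 0$, such that:
\begin{enumerate}
\item if $f$ is fixed by $\vp^m\Gamma_o$, then
$uf=\sum_{\s\in\Sigma_m}(-1)^{\dim\s}P_\s f$;
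\item if $f$ is fixed by $\Gamma_o$, then $uf=f$.
\end{enumerate}
\end{prop}

\proof Fix a chamber $Q_0$ having $o$ as a vertex. Given a chamber $Q$, we work
in an apartment containing $Q$ and $Q_0$. For a wall $H$ of $Q$, let $\ell_H$
be the signed distance to $H$, positive on $Q$. Call $H$ {\it outer} if it does
not separate $Q$ from $Q_0$. An outer wall has $\ell_H(o)\ge 0$, and a wall
with $\ell_H(o)>0$ is outer.

Let $\cI(Q)$ be the set of faces $\s$ of $Q$ such that all the walls of $Q$
containing $\s$ are outer. This means that $Q$ is the chamber closest to $Q_0$
among those having $\s$ as a face. So the sets $\cI(Q)$ partition the facets of
$\cB$. Let
$$u_Q=\sum_{\s\in\cI(Q)}(-1)^{\dim\s}P_\s.$$

Suppose that $\s,\tau\in\cI(Q)$, and that the walls of $Q$ containing $\tau$
are those containing $\s$, plus one more wall $H$. We claim that
\begin{equation}\label{cancel}
P_\s f=P_\tau f\quad\hbox{if $f$ is fixed by $\vp^m\Gamma_o$ and
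$\ell_H(o)>cm$.}
\end{equation}
Indeed, by (L2) the $a$-components of $M_\s$ and $M_\tau$ coincide, unless some
affine function $\ell=a-t$ defining a wall vanishes on $\tau$ and is positive
on $\s$. In that case the component of $M_\s$ is the larger one and equals
$M^a(t+0)$. It is contained in $\vp^mM_o$ as soon as $\ell(o)>m$. Since $\ell$
is positive on $Q$, it is a non negative combination of the $\ell_{H'}$, for
the walls $H'$ of $Q$ containing $\tau$, and the coefficient of $\ell_H$ is
positive. This coefficient takes only finitely many values, and all the $H'$
are outer, so $\ell(o)\ge\ell_H(o)/c$. Under the hypothesis of (\ref{cancel})
we conclude that $\Gamma_\s=\Gamma_\tau+(\Gamma_\s\cap\vp^m\Gamma_o)$, and the
claim follows.

Recall that $Q$ is a product of simplices. Let $H$ be an outer wall belonging
to a factor in which $Q$ and $Q_0$ differ. Some other wall of that factor is
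not outer, so adding or removing $H$ defines a sign reversing involution of
$\cI(Q)$. By (\ref{cancel}), $u_Qf=0$ if $f$ is fixed by $\vp^m\Gamma_o$ and
$\ell_H(o)>cm$.

If $Q$ is at distance $R$ from $o$, one of its walls has
$\ell_H(o)\ge R/c$, because $Q$ is bounded. For $R$ large, $Q$ and $Q_0$ differ
in the corresponding factor. Therefore $u_Qf=0$ outside $\cB(cm+c)$. We can
thus define $u=\sum_Qu_Q$, and the first assertion holds.

Now let $f$ be fixed by $\Gamma_o$, and apply (\ref{cancel}) with $m=0$. Each
factor of $Q$ has a wall with $\ell_H(o)>0$, so $u_Qf=0$ for all $Q\ne Q_0$. To
a face $\s\ne\{o\}$ of $Q_0$, associate the first factor in which $\s$ differs
from $o$, and the wall $H$ opposite to $o$ in that factor. Adding or removing
$H$ cancels these faces in pairs. Hence $uf=P_of=f$.

It remains to check equivariance. Call a set of chambers convex if it contains
the minimal galleries between its elements. Every finite set of chambers is
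contained in a finite convex one, for example the set of chambers fixed
pointwise by a small open subgroup. If a convex set contains $Q_0$, the set of
faces of its chambers $Q$ is the union of the corresponding $\cI(Q)$. So $uf$
is the sum of the $(-1)^{\dim\s}P_\s f$ over the faces of any large enough
finite convex set of chambers. This description is $G$-equivariant. \qed

\subsection{The discriminant}

From now until the end of this section we suppose that $W$ has regular
semisimple elements. They form an open set, because $\bG\times W^{\bA}\to W$ is
a submersion at these points. Note that a vector fixed by a maximal torus has a
closed orbit: its orbit under a Borel subgroup containing that torus is an
orbit of a unipotent group, hence closed, and the flag variety is complete.

Since invariants separate disjoint closed invariant sets, some non zero
invariant polynomial $D$ vanishes at all the elements that are not regular
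semisimple. Multiplying it by its Galois conjugates and taking a power, we may
suppose that $D$ is defined over $F$. For $W=\fg$ the usual discriminant will
do. The restriction of $D$ to $W^{\bA}$ is non zero, and therefore so is its
restriction to the zero weight space $W^0$ of $\bS$.

\begin{lemm}\label{volume}
Let $d=\dim\cB$ and fix $r\ge 0$. For $R\ge 1$ and $t>0$,
$$\sum_{\s\in\cB(R)}\vol\{X\in\vp^{-r}(W_o\cap W_\s),\ |D(X)|\le t\}\le
CR^d\,t^{1/c}.$$
\end{lemm}

\proof We recall the usual sublevel estimate. If a polynomial on $\cO^n$, of
bounded degree, has a coefficient of absolute value at least $b$, the set where
its absolute value is at most $t$ has volume $O((t/b)^\eta)$. Here $\eta>0$ and
the implied constant depend only on $n$ and the degree. For $n=1$ this follows
by factoring the polynomial over $\bar F$, and the general case follows by
induction and Fubini's theorem.

Let $\s\subset\cA$ and $L_\s=\vp^{-r}(W_o\cap W_\s)$. By (L2), this lattice
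contains a lattice of $W^0$ that does not depend on $\s$. So the supremum of
$|D|$ on $L_\s$ is bounded below. Applying the estimate in a basis of $L_\s$,
we see that the term indexed by $\s$ is at most $Ct^{1/c}\vol(L_\s)$. For
$y\in\s$, let
$$\delta(y)=\prod_{a(y)>0}q^{a(y)\dim\fg^a}.$$
By (L2) again, $\vol(L_\s)\le C\delta(y)^{-1}$. On the other hand the $K$-orbit
of $\s$ has at most $C\delta(y)$ elements, by the standard estimate for the
volume of double cosets \cite[I.1]{wal}. All the facets of a $K$-orbit give the
same term, and $\cB(R)$ contains $O(R^d)$ facets of $\cA$. \qed

\medskip
In place of the exponential we fix an analytic chart $\gamma$, from a
neighborhood of $0$ in $\fg$ to $G$, with $\gamma(0)=1$ and differential the
identity. On $V$ and $W$ we have
\begin{equation}\label{chart}
\gamma(Y)v=v+Yv+O(|Y|^2|v|).
\end{equation}
The next lemma is a quantitative form of the classical local constancy of
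Fourier transforms on the regular set.

\begin{lemm}\label{const}
Let $T\in J(\Omega_r)$ and $\Lambda=\vp^{-r}W_o$. There is an integer $k\ge 1$,
depending only on $\bG$, such that the following holds for $n$ large enough. If
$X\in\Lambda$ and $|D(X)|^k>Cq^{-n}$, the restriction of $\hat T$ to
$X+\vp^nW_o$ is a $\vp^{3n}W_o$-periodic function.
\end{lemm}

\proof Let $\mu(v,X)$ be the linear form $Y\mapsto\langle Yv,X\rangle$ on
$\fg$. Let $I_1,\ldots,I_s$ be homogeneous generators, of positive degree, of
the invariant polynomials on $V$. Suppose that over $\bar F$ we have
$D(X)\ne 0$, $\mu(v,X)=0$, and $I_j(v)=0$ for all $j$. Then $v$ annihilates
$\fg\cdot X$, so it is fixed by a maximal torus and its orbit is closed. Since
the $I_j$ vanish, $v=0$.

By the Nullstellensatz there is an integer $k$ such that, for each coordinate
$v_i$, the polynomial $(D(X)v_i)^k$ belongs to the ideal generated by $\mu$ and
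the $I_j$. This ideal is homogeneous in $v$, and the $I_j$ are bounded on
$\Omega_r$. Hence
\begin{equation}\label{loj}
|D(X)|^k|v|\le C\max(|\mu(v,X)|,1)\qquad{\rm for}\ X\in\Lambda,\
v\in\Omega_r,\ |v|\ge 1.
\end{equation}

Let $f_v$ be the product of $\psi(\langle v,\cdot\rangle)$ by the
characteristic function of $X+\vp^nW_o$. We must show that $\hat T(f_v)=0$ when
this character is non trivial on $\vp^{3n}W_o$, which implies that
$|v|\ge q^{3n}/c$. Suppose that $\hat T(f_v)\ne 0$. The support of $\hat f_v$
is the coset of $-v$ modulo the annihilator of $\vp^nW_o$, and it must meet
$\Omega_r=-\Omega_r$. Changing $f_v$ by a scalar, we may therefore suppose that
$v\in\Omega_r$.

Let $g=\gamma(Y)$, where $|Y|\le q^n/(c|v|)$ with $c$ large enough. By
(\ref{chart}), for $n$ large, $g$ preserves $X+\vp^nW_o$, and $gv-v$ belongs to
the annihilator of $\vp^nW_o$. Moreover $|Y|^2|v|=O(q^{-n})$. Therefore
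$$gf_v=\psi(\langle gv-v,X\rangle)f_v=\psi(\langle Yv,X\rangle)f_v.$$
Since $\hat T$ is invariant, this scalar equals one for all such $Y$. So
$|\mu(v,X)|\le Cq^{-n}|v|$, and (\ref{loj}) gives $|D(X)|^k\le Cq^{-n}$,
contrary to the hypothesis. \qed

\subsection{End of the proof of Theorem \ref{equiv}}

Let $T\in J_c(V)$ and $\Theta=\hat T$. Take any $r$ such that
$T\in J(\Omega_r)$, and let $\Lambda=\vp^{-r}W_o$. Since $r$ can be arbitrarily
large, it is enough to study $\Theta$ on $\Lambda$.

By Lemma \ref{domain}, we define a $G$-equivariant endomorphism $\Pi$ of
$\cS(W)$ by letting $\widehat{\Pi f}=1_{\Omega_r}\hat f$. We have
$\Theta\circ\Pi=\Theta$. For any invariant distribution $\Theta'$ on $W$,
$\Theta'\circ\Pi$ is the Fourier transform of an element of $J(\Omega_r)$. By
the finiteness property, there is therefore a finite dimensional subspace $E$
of $\Pi\cS(\Lambda)$ such that an invariant distribution vanishing on $E$
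vanishes on the whole of $\Pi\cS(\Lambda)$.

Choose $N$ so large that $\Gamma_o$ fixes every element of $E$, and let $u$ be
given by Proposition \ref{proj}. The distribution $\Theta\circ u-\Theta$ is
invariant and vanishes on $E$. Hence
\begin{equation}\label{key}
\Theta(f)=\Theta(u\Pi f)\qquad\forall f\in\cS(\Lambda).
\end{equation}

The distribution $\Theta\circ P_\s$ is a test function, by the explicit
description of $P_\s$. Since $\Pi$ is its own transpose,
$\theta_\s=\Theta\circ P_\s\circ\Pi$ is a test function as well. Moreover
$\theta_{g\s}=g\theta_\s$, and there are finitely many orbits of facets. So for
some $r'\ge r$,
\begin{equation}\label{bound}
|\theta_\s|\le C\,1_{\vp^{-r'}W_\s}\qquad\forall\s.
\end{equation}

For $X\in\Lambda$ and $m\ge 0$, let $f_{X,m}$ be the characteristic function of
$X+\vp^mW_o$ divided by its volume, and let $\Theta_m(X)=\Theta(f_{X,m})$. The
Fourier transform of $f_{X,m}$ is supported in a ball of radius $Cq^m$ and is
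periodic under a fixed lattice. By Lemma \ref{domain}, $\Pi f_{X,m}$ is fixed
by $\vp^{m'}\Gamma_o$ for some $m'\le cm+C$ independent of $X$. Then
(\ref{key}) and Proposition \ref{proj} give
\begin{equation}\label{series}
\Theta_m(X)=\sum_{\s\in\Sigma_{m'}}(-1)^{\dim\s}\int_W\theta_\s f_{X,m},
\qquad \Sigma_{m'}\subset\cB(cm+C).
\end{equation}
In particular $|\Theta_m|\le Cq^{cm}$.

Let $Z_m$ be the set of $X\in\Lambda$ such that
$|D(X)|^k\le Cq^{-\lfloor m/3\rfloor}$, with the constants of Lemma
\ref{const}. For $m$ large, this lemma shows that $\Theta_{m+1}=\Theta_m$
outside $Z_m$. Also, since $D$ is Lipschitz on $\Lambda$, $Z_m$ is a union of
cosets of $\vp^mW_o$. Using (\ref{series}), (\ref{bound}) and Lemma
\ref{volume}, we get
$$\int_\Lambda|\Theta_{m+1}-\Theta_m|\;\le\;
2\sum_{\s\in\cB(cm+C)}\int_{Z_m}|\theta_\s|\;\le\;Cm^dq^{-m/c}.$$
Together with the uniform bound, this yields
$$\int_\Lambda|\Theta_{m+1}-\Theta_m|^{1+\e}\le Cm^dq^{\e cm-m/c}.$$
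For $\e>0$ small enough, depending only on $\bG$ and $F$, the right hand side
decreases exponentially. So $\Theta_m$ converges in $L^{1+\e}(\Lambda)$. For
any $f\in\cS(\Lambda)$ we have $\int\Theta_mf=\Theta(f)$ when $m$ is large.
The limit therefore represents $\Theta$ on the whole of $\Lambda$. \qed

\section{Good and bad characteristic}

Recall that $p$ is {\it good} for $\bG$ if, in each simple factor, it divides
no coefficient of the highest root. The center of $\bG$ is smooth if and only
if the differentials of the simple roots are linearly independent.

\begin{theo}\label{main}
Suppose that $p$ is good for $\bG$ and that the center of $\bG$ is smooth.
There exists $\e>0$ such that:
\begin{enumerate}
\item $\hat T\in L^{1+\e}_{loc}(\fg)$ for every $T\in J_c(\fg^*)$;
\item $\hat T\in L^{1+\e}_{loc}(\fg^*)$ for every $T\in J_c(\fg)$, provided
that $p\ne 2$ or that $\bG_{\bar F}$ has no direct factor $PGL_2$.
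\end{enumerate}
In particular this applies to every convergent orbital integral.
\end{theo}

Under these hypotheses $W$ has regular semisimple elements. By Theorem
\ref{equiv}, we only need to establish the finiteness property. This is done in
the next two subsections.

\subsection{Tangent spaces to nilpotent orbits}

For a cocharacter $\l$, let $V^{\l>0}$ be the sum of its weight spaces of
positive weight, and $P_\l$ the associated parabolic subgroup. Call $v\in V$
{\it nilpotent} if $v\in V^{\l>0}$ for some $\l$ defined over $F$. Let $F_s$ be
a separable closure of $F$. We use two known results.

\begin{enumerate}
\item[(a)] If $v\ne 0$ is nilpotent, there is a cocharacter $\l$ of $\bG_{ad}$,
defined over $F$, such that $v\in V^{\l>0}$ and $P_\l$ contains the stabilizer
of $v$ in $\bG_{ad}(F_s)$. This is Hesselink's optimal cocharacter
\cite{hess}; see also \cite[Theorems 4.5 and 4.7]{bmrt}.
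\item[(b)] Let $\bH$ be a product of general linear groups and of split simply
connected simple groups, not of type $A$, for which $p$ is good. Then its Lie
algebra $\fh$ has a non degenerate invariant bilinear form, and the
centralizers in $\bH$ of the elements of $\fh$ are smooth \cite[2.9]{jan}.
\end{enumerate}

\begin{lemm}\label{tangent}
Suppose that $p$ is good and that the center of $\bG$ is smooth. For every
nilpotent $v\ne 0$ in $V$, there is a cocharacter $\l$ of $\bG$, defined over
$F$, such that
$$v\in V^{\l>0}\subset\fg\cdot v.$$
\end{lemm}

\proof Take $\l$ as in (a). A positive multiple of $\l$ lifts to $\bG$, and the
inclusion can be checked over $F_s$. Choose $\bH$ over $F_s$ as in (b), with
adjoint group $\bG_{ad}$. Both centers are smooth, so $\fg$ and $\fh$ map onto
$\fg_{ad}$. Consider the $\bG_{ad}$-module $M=\fg\times_{\fg_{ad}}\fh$. It maps
onto $\fg$ and onto $\fh$, and the two kernels are trivial modules.

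Let $\fg_{sc}$ be the Lie algebra of the simply connected cover of $\bG_{ad}$.
It maps to $M$, and the cokernel is a trivial module. Since $\fg_{sc}\to\fh$ is
injective, the kernel of $M\to\fh$ embeds in that cokernel, and is therefore a
direct summand of $M$. Thus $M$ is the sum of $\fh$ and of a trivial module. In
particular it is self-dual.

We conclude that $V$ is either a quotient of $M$ by a trivial submodule, or a
submodule of $M$ with trivial quotient. In both cases $V$ and $M$ have the same
weight spaces of non zero weight, for any cocharacter. So the nilpotent vector
$v$ is the image of, or is equal to, some $e\in\fh$.

The centralizer of $e$ in $\bH$ is smooth, so its $F_s$-points are dense. They
fix $v$, and by (a) this centralizer is contained in the parabolic subgroup of
$\bH$ defined by $\l$. Its Lie algebra $\ker({\rm ad}\,e)$ is thus contained in
$\fh^{\l\ge 0}$. Taking orthogonals we get $[\fh,e]\supset\fh^{\l>0}$, whence
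$\fg\cdot v\supset V^{\l>0}$. \qed

\subsection{The finiteness property}

\begin{prop}
Suppose that $p$ is good and that the center of $\bG$ is smooth. Then $\fg$ and
$\fg^*$ have the finiteness property.
\end{prop}

\proof It is enough to consider $J(\Omega_r)$ and a lattice $L$ homothetic to
$V_o$. Call $v$ {\it reducible} if, on invariant distributions, the linear form
$T\mapsto T(1_{v+L})$ is a combination of the forms $T\mapsto T(1_{v'+L})$ with
$|v'|<|v|$. We prove that every $v\in\Omega_r$ of large enough norm is
reducible. Since $T\in J(\Omega_r)$ vanishes on the cosets that do not meet
$\Omega_r$, its values on all the cosets of $L$ will then be determined by its
values on finitely many of them.

Otherwise, there is a sequence of non reducible $v_n\in\Omega_r$ with
$|v_n|\to\infty$. Choose $t_n\in F$ such that $|t_nv_n|=1$, and write
$v_n\in k_n\vp^{-r}V_{x_n}$, with $k_n\in K$ and $x_n\in\cA$. We may suppose
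that $t_nv_n\to v$, that $k_n$ converges, and that the $x_n$ belong to the same
closed Weyl chamber. If a weight $a$ is non positive on this chamber, the
$a$-component of $k_n^{-1}v_n$ is bounded. It follows that $v$ is nilpotent.

Let $\l$ be given by Lemma \ref{tangent}. Conjugating it by $P_\l(F)$ does not
change $V^{\l>0}$. So we may suppose that it takes its values in a maximal
split torus whose apartment contains $o$. Then $L$ and $V_o$ are graded by
$\l$. For $s=\l(\vp)$ we have $|sv|<1$. Choose a lattice $\fa\subset\fg$ such
that $\fa\cdot v\supset s^{-1}(L\cap V^{\l>0})$, and let $L'=L+\fa\cdot v$.
Then $sL'\supset L$.

For $n$ large and all $Y\in\fa$, the element $\gamma(t_nY)$ preserves $L$, and
by (\ref{chart}),
$$\gamma(t_nY)v_n\equiv v_n+Yv \pmod L.$$
Every coset of $L$ in $v_n+L'$ is thus conjugate to $v_n+L$. For any invariant
$T$ we get
$$[L':L]\,T(1_{v_n+L})=T(1_{v_n+L'})=T(1_{sv_n+sL'}).$$
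But $sv_n+sL'$ is a union of cosets of $L$, and for $n$ large all its elements
have norm less than $|v_n|$. So $v_n$ is reducible, a contradiction. \qed

\medskip
This completes the proof of Theorem \ref{main}. Our argument neither uses nor
proves Harish-Chandra's pointwise bound.

\medskip\noindent {\it Question A}. Under the hypotheses of Theorem \ref{main},
and for $D$ the usual discriminant of $\fg$, is $|D|^{1/2}\hat T$ locally
bounded for every $T\in J_c(\fg^*)$?

\subsection{Counterexamples}

For split groups, none of our hypotheses can be removed.

\begin{theo}\label{sharp}
Let $\bG$ be split over a local field of characteristic $p>0$. The Fourier
transforms of all the elements of $J_c(\fg)$ are locally integrable if and only
if $p$ is good, the center of $\bG$ is smooth, and $\bG$ has no direct factor
$PGL_2$ when $p=2$.
\end{theo}

\proof It remains to prove that the conditions are necessary. We will use twice
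the following remark. Consider an analytic map to $F^n$, from a manifold of
dimension at most $n$, whose differential is nowhere surjective. Then its image
has measure zero. Indeed, locally the source is covered by $O(\rho^{-n})$ balls
of radius $\rho$, whose images have volume $O(\rho^{n+1})$.

We may take $\bG$ and a Borel subgroup $\bA\bU$ defined over ${\mathbb F}_p$,
and $K=\bG(\cO)$. Let $B$ be the group of $F$-points of this Borel subgroup.
Grade $\fg$ by the height of the roots, so that $\bU$ has Lie algebra
$\fn=\fg_{\ge 1}$. The set $\cN=K\fn$ is a closed invariant cone, contained in
$G\fg(\cO)$. For a bounded measurable $B$-invariant function $\varphi$ on
$\fn$, let
$$T_\varphi(f)=\int_K\int_\fn f(kv)\varphi(v)\,dv\,dk.$$
The inner integral defines a density on $G/B$, so $T_\varphi\in J(\cN)$.

\smallskip
Suppose first that $h_\alpha=0$ for some root, as happens when $p=2$ and
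$PGL_2$ is a direct factor. The Fourier transform of $T_1$ is a non zero measure
supported on $K\fn^\perp$. This set is the image of the map
$G\times_B\fn^\perp\to\fg^*$, between manifolds of the same dimension. At the
point $(1,X)$, its Jacobian is, up to a constant, the determinant of the
pairing $X([\cdot,\cdot])$ between $\fg_{\le -1}$ and $\fn$. This pairing is
triangular with respect to the height, with diagonal entries $\pm X(h_\alpha)$.
So the Jacobian vanishes identically, $K\fn^\perp$ has measure zero, and
$\hat T_1$ is not a function.

\smallskip
In the two remaining cases we show that $J(\cN)$ has infinite dimension. Since
$\cN$ is a cone, the dimension of the restriction of $J(\cN)$ to the
$\vp^nL$-periodic test functions does not depend on $n$, so it must then be
infinite. The finiteness property fails, and we conclude by the first part of
Theorem \ref{equiv}.

Note that if the components of $v\in\fn$ on the simple roots are all non zero,
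and $gv\in\fn$, then $g\in B$ by the Bruhat decomposition. So $\varphi$ extends
to an invariant function defined almost everywhere for the measure $T_1$, and
$T_\varphi=\varphi T_1$. It is thus enough to find infinitely many functions
$\varphi$ that are linearly independent modulo null sets.

If the center is not smooth, there are integers $n_\alpha$, indexed by the
simple roots and not all divisible by $p$, such that $\sum n_\alpha\alpha$ is
$p$ times a character of $\bA$. We take
$\varphi(v)=\chi(\prod v_\alpha^{n_\alpha})$, where $\chi$ runs over the
infinitely many characters of $F^\times/(F^\times)^p$.

\smallskip
Finally, suppose that the center is smooth and that $p$ is bad. Let $e$ be the
sum of the simple root vectors. By a result of Springer \cite[\S 2]{spr}, there
is an integer $j\ge 1$ such that $[\fg_{j-1},e]\ne\fg_j$. (In a simple factor
for which $p$ is bad, $p$ is not an exponent, so $\dim\fg_p=\dim\fg_{p+1}$,
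while $e^{[p]}$ is a non zero element of $\fg_p$ commuting with $e$.) Take $j$
minimal. Since the center is smooth, $j\ge 2$.

Let $\bU'$ be the reduced stabilizer in $\bU$ of $e$ modulo $\fg_{\ge j}$.
Taking the component of degree $j$ of $ge-e$ defines a homomorphism
$\pi:\bU'\to\fg_j$ over ${\mathbb F}_p$. Its differential takes values in
$[\fg_{j-1},e]$. The induced morphism $\bU'/(\ker\pi)_{red}\to\fg_j$ is finite,
its source is smooth, and its differential is nowhere surjective. Its image on
$F$-points is therefore a closed subgroup of measure zero. So infinitely many
unitary characters $\chi$ of $\fg_j$ are trivial on $\pi(\bU'(F))$.

For such a character, let
$$\varphi(b(e+y))=\chi(y_j)\qquad{\rm for}\ b\in B,\ y\in\fg_{\ge j},$$
and $\varphi=0$ elsewhere. This is well defined: if $b(e+y)=e+y'$, then $b$ is
the product of a central element by some $g\in\bU'(F)$, and
$y'_j=y_j+\pi(g)$. By the minimality of $j$, the map $(b,y)\mapsto b(e+y)$ is a
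submersion to $\fn$. Its image is open, and our functions $\varphi$ are
continuous on it. They are linearly independent, since their restrictions to
$e+\fg_j$ are. \qed

\medskip\noindent {\it Remark}. For $PGL_2$ in characteristic two, $T_1$ is the
integral over a single nilpotent orbit. So local integrability can fail even
for orbital integrals. The first two constructions also apply to $\fg^*$, with
$\fn$ replaced by the annihilator of the Borel subalgebra and $h_\alpha$ by
$d\alpha$. In particular, for split groups the smoothness of the center is
necessary for $J_c(\fg^*)$ as well. We have not proved that every bad prime
must be excluded for $\fg^*$.

\medskip
When the finiteness property fails, our argument produces a non integrable
Fourier transform, but does not say that it comes from a single orbit. This
leaves open the following question.

\medskip\noindent {\it Question B}. Suppose only that $W$ has regular
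semisimple elements. Is the Fourier transform of every convergent orbital
integral on $V$ locally integrable?

\end{document}
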